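\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A figure of equilibrium with a sharp edge]{From a Maclaurin spheroid to a homogeneous figure of equilibrium with a sharp edge}
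\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study axisymmetric figures of equilibrium of a homogeneous, incompressible, self-gravitating liquid in rigid rotation. We prove that a connected family of lens-shaped figures leaves the Maclaurin sequence at its first axisymmetric bifurcation point and continues up to the mass-shedding limit. The limiting body is analytic except along its equator, where the effective gravity vanishes and the two faces meet at a right angle. This family was conjectured by Bardeen in 1971, and its endpoint was found numerically by Ansorg, Kleinw\"achter and Meinel.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the shapes that a liquid of constant density can take when it rotates rigidly under its own gravity. Write $x=(x_1,x_2,z)\in\R^3$ and $r^2=x_1^2+x_2^2$. Let $G(x)=1/(4\pi|x|)$, and let $U_D=G*\one_D$ be the Newtonian potential of a bounded open set $D$. Then $D$ is a \emph{figure of equilibrium} with angular velocity $\omega$ if, for $\lambda=2\omega^2$ and some constant $C$, the pressure satisfies
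\begin{equation}\label{eq:main}
p:=U_D+\frac{\lambda}{4}r^2-C,\qquad p=0\ \text{ on }\partial D,\qquad p>0\ \text{ in }D .
\end{equation}
We regard $p$ as a function on $\R^3$, so that $\Delta p=\lambda-\one_D$. The vector $\nabla p$ is the effective gravity. A body is at the \emph{mass-shedding limit} if $\nabla p$ vanishes on its equator, that is, if the liquid there moves at orbital speed.

The Maclaurin spheroids solve \eqref{eq:main}, and none of them sheds mass. Their first axisymmetric bifurcation occurs at the axis ratio $b_*\approx0.17126$, or eccentricity $0.98523$. Bardeen \cite{Bar} conjectured that two sequences of figures start there. One pinches at the center and turns into a ring. The other was computed by Ansorg, Kleinw\"achter and Meinel \cite{AKM}, who found that its members are lens-shaped and that it ends at a mass-shedding figure of axis ratio about $0.19224$. We prove that this second family exists globally and reaches the mass-shedding limit, and we determine the singularity that forms there.

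\subsection{Main results}
We normalize the equatorial radius to $1$ and consider bodies of the form
\[
D_H:=\{x:\ r<1,\ z^2<H(r^2)\},\qquad h(r):=\sqrt{H(r^2)} .
\]
Spheroids correspond to affine $H$. Axisymmetric functions are written as functions of $(r,z)$, and $g:=-\partial_rp(1,0)$ denotes the effective gravity at the equator.

\begin{theorem}[A figure with an edge]\label{thm:edge}
There exist $\omega>0$ and a continuous, convex, strictly decreasing function $H$ on $[0,1]$, with $H(1)=0$, such that $D_H$ is a figure of equilibrium and:
\begin{enumerate}
\item Away from the equator, $\partial D_H$ is real analytic and $\nabla p\neq0$ on it.
\item On the equator, $\nabla p=0$.
\item $h'(r)\to-1$ as $r\to1$. Thus the two faces meet at a right angle.
\end{enumerate}
\end{theorem}

The figure is obtained as a limit of smooth ones. The exact definition of $b_*$ is given in Lemma \ref{lem:Lambda}.

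\begin{theorem}[The global branch]\label{thm:branch}
There is a family $\mathcal C$ of figures of equilibrium $D_H$ with $\omega>0$, connected in the $C^4$ topology of surfaces, such that:
\begin{enumerate}
\item $\mathcal C$ contains the Maclaurin spheroid of axis ratio $b_*$.
\item Every other member has an analytic boundary, with $H''>0$ and $-1<H'<0$ on $[0,1]$.
\item On $\mathcal C$, the gravity $g$ takes every value in $(0,g_*]$, where $g_*$ is its value for that spheroid.
\item Along a sequence in $\mathcal C$, the functions $H$ converge uniformly to one as in Theorem \ref{thm:edge}, and the angular velocities converge as well.
\end{enumerate}
\end{theorem}

We do not claim that $\mathcal C$ is a single arc or that the limiting figure is unique. Bardeen's other sequence, which leads to the rings, is not treated here.

\subsection{Our contributions}
The first contribution is a shape property that persists along the branch. Abstract continuation allows a branch to pinch, to flatten, or to return to the Maclaurin sequence, and the computations in \cite{AKM} show that pinching does occur on neighboring branches. We prove in Section \ref{sec:convex} that a smooth figure in our class with convex $H$ either is a spheroid or has $H''>0$ everywhere. At a zero of $H''$ we inscribe the osculating spheroid and study the gravity along it. An argument inside the spheroid shows that this gravity, suitably normalized, is strictly concave at the contact point. An argument outside shows that it cannot be.

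The second contribution is the control of the end of the branch. Maclaurin spheroids can be arbitrarily thin, but we show in Section \ref{sec:thin} that the other figures in our class cannot. The only remaining loss of compactness is $g\to0$. In Section \ref{sec:corner} we exclude both a cusp and a blunt rim for the limit.

\subsection{Related work}
Figures close to the ellipsoids were studied by Poincar\'e \cite{Poi} and Lyapunov. The perturbation theory, which also covers thin rings, is presented in \cite{Lic}, and the linear theory in \cite{Cha}. The global picture of the axisymmetric branches comes from numerical work \cite{ES,AKM}. For compressible stars with a differential rotation law, Strauss and Wu \cite{SW} constructed global continua and gave alternatives for their ends. To our knowledge, no homogeneous figure at the mass-shedding limit has been constructed before, and the end of a non-ellipsoidal branch issuing from the Maclaurin sequence has not been identified rigorously.

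The model for such results is the Stokes wave of greatest height \cite{AFT}. The planar analogue of \eqref{eq:main} describes rotating vortex patches. For these, global branches were obtained in \cite{HMW}, singular boundary points were analyzed in \cite{WZZ}, and Huang, Tong and Zheng \cite{HTZ} recently constructed patches with right-angle corners. Right angles are typical of the unstable obstacle problem \cite{MW,ASW}, and our analysis of the edge uses the approximation by harmonic quadratic polynomials from \cite{ASW}.

Section \ref{sec:setup} introduces the class of shapes and the equation for the boundary. Section \ref{sec:apriori} proves the two a priori properties, and Section \ref{sec:limit} proves the theorems. The appendix contains the facts about spheroidal and harmonic functions that we need.

\section{Lens-shaped figures of equilibrium}\label{sec:setup}

We write $s=r^2$ and $t=z^2$, and fix $\alpha\in(0,1)$. Besides classical potential theory and elliptic regularity, we use three published results.

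\begin{itemize}
\item[(F)] If $U_D$ is constant on the boundary of a bounded open set $D\subset\R^3$, then $D$ is a ball \cite{Fra}.
\item[(LR)] For an embedding $\Phi:\Sph\to\R^3$, let
\[
\cS_\Phi f(\theta):=\int_{\Phi(\Sph)}G(\Phi(\theta)-y)\,f(\Phi^{-1}(y))\,dS_y .
\]
For $m\geq1$, the map $(\Phi,f)\mapsto\cS_\Phi f\in C^{m,\alpha}$ is real analytic in $\Phi\in C^{m,\alpha}$ and $f\in C^{m-1,\alpha}$ \cite{LR}.
\item[(KNS)] Let $u$ be $C^1$ near a $C^2$ surface $\Gamma$, and $C^2$ up to $\Gamma$ from each side. If $\Delta u$ is constant on each side, and $u=0$, $\nabla u\ne0$ on $\Gamma$, then $\Gamma$ is analytic \cite{KNS}.
\end{itemize}

\subsection{The invariant set $\cV$}
Let $\cV$ be the set of convex, nonincreasing, $1$-Lipschitz functions $H$ on $[0,1]$, with $H(1)=0<H(0)$, such that for $D=D_H$ and some $\lambda\geq0$, $C\in\R$,
\[
p(r,h(r))=0\qquad(0\leq r\leq1).
\]
We call such a $D$ a \emph{lens}, and a \emph{regular lens} if $g>0$. With the polar radius $b:=\sqrt{H(0)}$, the constants are
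\begin{equation}\label{eq:constants}
C=U_D(0,b),\qquad \lambda=4\bigl(U_D(0,b)-U_D(1,0)\bigr).
\end{equation}
If $H_j\in\cV$ and $H_j\to H$ uniformly, the potentials converge in $C^{1,\beta}_{\rm loc}$ for every $\beta<1$. Hence $\lambda$, $C$ and $g$ converge, and $H\in\cV$ provided that $H(0)>0$.

\begin{lemma}\label{lem:basic}
Let $D$ be a lens.
\begin{enumerate}
\item We have $p_z<0$ for $z>0$, $H>0$ on $[0,1)$, $p>0$ in $D$, $\lambda<1$, and $p_r\leq0$ in $\overline D$. In particular, $D$ is a figure of equilibrium.
\item Near a point of $\partial D$ where $\nabla p\neq0$, the surface is analytic, and $p$ extends analytically across it from each side.
\item If $D$ is not a ball, then $\lambda>0$. If it is also regular, then $H\in C^\infty[0,1]$ and $-1<H'<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Integration in the vertical variable gives, for $z>0$,
\begin{equation}\label{eq:pz}
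-p_z(x)=\int_{|y|<1}\Bigl[G\bigl(x-(y,h(|y|))\bigr)-G\bigl(x-(y,-h(|y|))\bigr)\Bigr]dy>0 .
\end{equation}
Suppose that $H=0$ on $[s_1,1]$ with $s_1<1$. On the plane $z=0$, the potential is then affine in $s$ on $[s_1,1]$, and by analyticity on $[s_1,\infty)$. This is impossible, since it is positive and tends to zero. By \eqref{eq:pz}, $p>0$ in $D$, and therefore $\lambda<1$. Finally, $\partial_1p$ is harmonic in $D\cap\{x_1>0\}$ and nonpositive on the boundary of this set, because $h$ is nonincreasing.

(2) The surface is locally $C^{1,\alpha}$ by the implicit function theorem. Let $n$ be its outer normal. If the surface is locally $C^{m,\alpha}$, then the single layer potential $\nabla U_D=-G*(n\,dS)$ is locally $C^{m,\alpha}$ up to it from each side. Hence $n=-\nabla p/|\nabla p|$ is $C^{m,\alpha}$. By induction the surface is smooth, and by (KNS) it is analytic. The extensions exist by analytic regularity for the Dirichlet problem.

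(3) The first claim is (F). Let $D$ be regular. Near the equator its surface is $s=S(t)$ with $S$ smooth, and $S'\leq-1$ by the Lipschitz bound. So $H$ is smooth and $H'<0$. Consider
\[
W:=(z\partial_1-x_1\partial_z)U_D=G*\bigl[2x_1z\,(1+H'(s))\,\delta(H(s)-t)\bigr].
\]
Its source is odd in $x_1$ and in $z$, and nonnegative on $\{x_1,z>0\}$. So $W\geq0$ on that set. On $\partial D$ we have $\nabla p=\kappa\,(H'x_1,H'x_2,-z)$ with $\kappa$ continuous and positive. Thus, for $x_1,z>0$,
\[
\kappa x_1z(1+H')=(z\partial_1-x_1\partial_z)p=W+\tfrac\lambda2x_1z\geq\tfrac\lambda2x_1z .
\]
It follows that $1+H'\geq\lambda/(2\max\kappa)>0$.
\end{proof}

\subsection{The maps $\cF$ and $\cG$}
Let $X$ be the space of functions in $C^{4,\alpha}(\Sph)$ that depend only on $\nu:=\theta_3^2\in[0,1]$ and vanish at $\nu=0$ and $\nu=1$. An even $C^4$ function is a $C^2$ function of the square of its argument, so $X$ embeds continuously in $C^2[0,1]$. For $b>0$ and $\phi\in X$ with $\phi<1$, let $D$ be the body bounded by
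\[
\Phi(\theta):=(1-\phi(\theta))^{-1/2}\,(\theta_1,\theta_2,b\theta_3).
\]
On this surface $s=(1-\nu)/(1-\phi)$ and $t=b^2\nu/(1-\phi)$. Suppose that $\phi$ is convex in $\nu$. Then $M:=1-\phi-(1-\nu)\phi'$ and $N:=1-\phi+\nu\phi'$ are both at least $1$, and differentiation shows that $D=D_H$ with
\begin{equation}\label{eq:Hphi}
H'=-b^2\frac NM,\qquad H''=\frac{b^2(1-\phi)^3}{M^3}\,\phi'' .
\end{equation}

Define $\lambda$ and $C$ by \eqref{eq:constants}, define $p$ by the formula in \eqref{eq:main}, and set
\[
\cF(b,\phi):=p\circ\Phi\in X .
\]
The potential of a spheroid is affine in $(s,t)$ inside the spheroid, so $\cF(b,0)=0$. These are the Maclaurin solutions, and they are regular lenses for $b\leq1$. Put $L_b:=D_\phi\cF(b,0)$ and $v_*:=4\nu(\nu-1)$.

\begin{lemma}\label{lem:linear}
The map $\cF$ is real analytic, and:
\begin{enumerate}
\item At a regular lens, $D_\phi\cF$ is the sum of an isomorphism and a compact operator.
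\item For $0<b\leq1$, the kernel of $L_b$ contains a nonzero convex function only if $b=b_*$. Moreover, $\ker L_{b_*}=\R v_*$.
\item The map $(\dot b,\dot v)\mapsto\dot b\,(\partial_bL_b)|_{b_*}v_*+L_{b_*}\dot v$ is an isomorphism from $\R\times\{\dot v\in X:\dot v(\frac12)=0\}$ onto $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divergence theorem gives $2U_D\circ\Phi=\cS_\Phi[\Phi\cdot n]-\Phi\cdot\cS_\Phi[n]$, so analyticity follows from (LR). Up to terms of finite rank, which come from the variations of $\lambda$ and $C$,
\begin{equation}\label{eq:DF}
D_\phi\cF[\dot\phi]=\frac{(x\cdot\nabla p)\circ\Phi}{2(1-\phi)}\,\dot\phi+\cS_\Phi\Bigl[\frac{\Phi\cdot n}{2(1-\phi)}\,\dot\phi\Bigr].
\end{equation}
On the boundary of a regular lens, $x\cdot\nabla p$ is smooth and negative. The second term is compact by (LR). This proves (1).

Let $\phi=0$ and $b<1$, and put $c=\sqrt{1-b^2}$, $\zeta=b/c$. By Appendix \ref{app:spheroidal}, the layer $P_n(\theta_3)\,d\theta$ on the spheroid has surface potential $c^{-1}\Lambda_n(\zeta)P_n(\theta_3)$. Inside, $p=p(0)(1-s-t/b^2)$. We also have $p_z=-G*(n_z\,dS)$ and $n_z\,dS=\theta_3\,d\theta$. Comparing the two expressions for $p_z$ gives $x\cdot\nabla p=-2p(0)=-\zeta\Lambda_1$ on the surface. Next, $\Phi\cdot n\,dS=b\,d\theta$, and the terms omitted in \eqref{eq:DF} are affine in $\nu$. Therefore, for even $n\geq4$, the operator $L_b$ multiplies the $n$th Legendre coefficient by
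\[
e_n(b)=\tfrac12\zeta\bigl(\Lambda_n(\zeta)-\Lambda_1(\zeta)\bigr).
\]
For $b=1$ the same computation gives $e_n=\frac12(\frac1{2n+1}-\frac13)\ne0$.

These coefficients determine an element of $X$. By Lemma \ref{lem:Lambda}, at most one $e_n(b)$ vanishes. A kernel element is therefore a multiple of one $P_n$ plus an affine function of $\nu$. As a function of $\nu\in(0,1)$, $P_n$ changes sign $n/2$ times, so convexity forces $n=4$. Lemma \ref{lem:Lambda} now gives (2), together with $e_4'(b_*)\ne0$. The map in (3) has index zero. If it annihilates $(\dot b,\dot v)$, the fourth Legendre coefficient gives $\dot b=0$, and then $\dot v=0$ by (2).
\end{proof}

To remove the Maclaurin solutions, we write $\phi=\eps v$ with $v(\frac12)=-1$ and set
\[
\cG(\eps,b,v):=\eps^{-1}\cF(b,\eps v),\qquad\cG(0,b,v):=L_bv .
\]
This map is analytic. The set that we shall follow is
\[
\cZ:=\bigl\{(\eps,b,v):\ \eps\geq0,\ \ \cG=0,\ \ v''>0\text{ on }[0,1],\ \ \lambda>0,\ \ b^2(1+\eps v'(1))<1\bigr\}.
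\]
The last condition says that $H'(0)>-1$. By \eqref{eq:Hphi}, Lemma \ref{lem:basic}(1) and Hopf's lemma, each point of $\cZ$ gives a regular lens, which is not a spheroid if $\eps>0$. By Lemma \ref{lem:linear}(2), the only point of $\cZ$ with $\eps=0$ is $Z_*:=(0,b_*,v_*)$. Note that $\cZ$ is relatively open in $\{\cG=0,\ \eps\geq0\}$.

\subsection{Roadmap for the proofs}
There are four steps.
\begin{enumerate}
\item A regular lens that is not a spheroid has $H''>0$ (Proposition \ref{prop:convex}).
\item A lens that is not a spheroid cannot be thin (Proposition \ref{prop:thin}).
\item The component of $Z_*$ in $\cZ$ is not compact. By the first two steps, $g\to0$ along a sequence in it (Lemmas \ref{lem:compact} and \ref{lem:noncompact}).
\item A lens with $g=0$ has a right-angled edge (Proposition \ref{prop:corner}).
\end{enumerate}

\begin{remark}
Convexity in the square of the space variable serves as an invariant shape constraint for self-similar profiles in \cite{HQWW,HQSW}. There a nonlinear map preserves the whole constraint set, and Schauder's theorem applies. We show only that solutions cannot leave the set, so we use continuation instead. Preserving convexity under deformation is a method of Caffarelli and Friedman \cite{CF}. Comparing the gradient from the two sides along a flat part of a free boundary is a device from Bernoulli problems; see \cite{AHPS}. We also use the sliding method \cite{BN}.
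\end{remark}

\section{Properties of lenses}\label{sec:apriori}

\subsection{Strict convexity}\label{sec:convex}
We begin with the main step.

\begin{proposition}\label{prop:convex}
If $D_H$ is a regular lens and not a spheroid, then $H''>0$ on $[0,1]$.
\end{proposition}

\begin{proof}
Suppose that $H''(s_0)=0$, and let $\ell$ be the tangent line of $H$ at $s_0$. By convexity and Lemma \ref{lem:basic}(3), $E:=\{t<\ell(s)\}$ is an oblate spheroid contained in $D$. Hence
\begin{equation}\label{eq:pE}
p\geq0\quad\text{and}\quad p\not\equiv0\qquad\text{on }\partial E .
\end{equation}
We work in the meridian quadrant $\{r,z\geq0\}$. Let $x_0$ be the contact point over $s_0$, and let $\rho$ be the distance to $x_0$. If $0<s_0<1$, then $H'''(s_0)=0$ by convexity, and we put $k=4$. If $s_0\in\{0,1\}$, then $|s-s_0|=O(\rho^2)$ along the surfaces, and we put $k=6$. In both cases $H-\ell=O(\rho^k)$, so the gap between $\partial E$ and $\partial D$ is $O(\rho^k)$.

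The rescaling $p\mapsto c^{-2}p(c\,\cdot)$ preserves $\lambda$, so we may assume that $E$ has focal radius $1$. We use the coordinates $(\zeta,\nu)\in[0,\infty)\times[0,1]$ of Appendix \ref{app:spheroidal}, in which $\partial E=\{\zeta=\zeta_0\}$. Along either surface, $(\nu-\nu_0)^2=c_0\rho^{k-2}+O(\rho^{k-1})$ with $c_0>0$, where $x_0=(\zeta_0,\nu_0)$. Define the smooth function
\[
j(\nu):=\partial_\zeta p(\zeta_0,\nu).
\]
Let $q^-$ and $q^+$ be the functions of Lemma \ref{lem:ruled}, affine in $\nu$, such that
\[
\Delta q^-=\lambda-1,\qquad\Delta q^+=\lambda,\qquad q^\pm=0,\quad\partial_\zeta q^\pm=j(\nu_0)+j'(\nu_0)(\nu-\nu_0)\ \text{ on }\partial E .
\]

\emph{Step 1: the interior problem gives $j''(\nu_0)<0$.}
Assume that $j''(\nu_0)\geq0$, and let $w=p-q^-$ in $\overline E$. It is harmonic for $0<\zeta<\zeta_0$. On $\partial E$ it satisfies $w=p=O(\rho^k)$ and
\[
-\partial_\zeta w=-\tfrac12c_0\,j''(\nu_0)\rho^{k-2}+O(\rho^{k-1}).
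\]
By \eqref{eq:pE}, $w$ is not constant. Lemma \ref{lem:rays} gives three segments $I_1,I_2,I_3$ issuing from $x_0$ into $E$, in this order, on which $w$ is negative, positive and negative. Near the focal disc, $p$ is a smooth function of $(s,t)$, hence of $(\zeta^2,\nu)$. Consequently
\begin{equation}\label{eq:flux}
\partial_\zeta w(0,\nu)=-\partial_\zeta q^-(0,\nu)\quad\text{is affine in }\nu .
\end{equation}

Consider the components of $\{w<0\}$ in $[0,\zeta_0]\times[0,1]$ that contain $I_1$ and $I_3$. If they coincide, we complete the two segments to a Jordan curve lying in $\{w<0\}\cup\{x_0\}$.

Suppose instead that they differ. On each of them $w$ attains a negative minimum. By \eqref{eq:pE} and the strong maximum principle in $\R^3$, it does so on $\{\zeta=0\}$, at a point where $\partial_\zeta w\geq0$. By \eqref{eq:flux}, $\partial_\zeta w\geq0$ on the whole segment $J\subset\{\zeta=0\}$ between these two points. We extend $I_1$ and $I_3$ within their components to the ends of $J$, and close the curve with $J$.

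In either case the curve encloses the initial part of $I_2$. Indeed, exactly one of the two sectors at $x_0$ bounded by $I_1$ and $I_3$ is enclosed, and the sector that does not contain $I_2$ leaves $\overline E$. So $w$ has a positive maximum over the enclosed region. This maximum cannot be interior. It must therefore lie in the relative interior of $J$, where Hopf's lemma for \eqref{eq:laplace} gives $\partial_\zeta w<0$. This is a contradiction.

\emph{Step 2: a closed curve in the exterior.}
Now let $w=p-q^+$ outside $E$. There $\Delta w=-\one_D\leq0$, and $w\geq0$ on $\partial E$. Since $\nabla p$ is continuous across $\partial D$ and the gap is $O(\rho^k)$, on $\partial D$ we have
\[
w=O(\rho^k),\qquad\partial_\zeta w=\tfrac12c_0\,j''(\nu_0)\rho^{k-2}+O(\rho^{k-1}).
\]
By Step 1, Lemma \ref{lem:rays} applies to the analytic extension of $w$ from outside $D$. We obtain segments $I_1,I_2,I_3$ issuing from $x_0$ into the exterior of $D$, on which $w$ is negative, positive and negative.

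As $\zeta\to\infty$, Lemma \ref{lem:ruled}(1) and the decay of $U_D$ give constants $\gamma_0,\gamma_2$ with
\[
w=\gamma_0+\gamma_2(3\zeta^2+1)(3\nu-1)+o(1)\qquad\text{in }C^1(0\leq\nu\leq1).
\]
If $\gamma_2=0$, then $\gamma_0<0$, since otherwise the minimum principle would give $w\geq0$. Thus, for large $\zeta_1$, the function $w(\zeta_1,\cdot)$ is either negative or monotone. In both cases the set where it is negative is an interval.

By the minimum principle, the components of $\{w<0\}$ in $[\zeta_0,\zeta_1]\times[0,1]$ that contain $I_1$ and $I_3$ both meet this interval. So they coincide. We may therefore complete $I_1$ and $I_3$ to a Jordan curve which, apart from $x_0$, lies in $\{w<0,\ \zeta>\zeta_0,\ 0<\nu<1\}$. Let $\cR$ be its interior. As before, $\cR$ contains the initial part of $I_2$. Hence
\begin{equation}\label{eq:R}
w\leq0\ \text{ on }\partial\cR,\qquad\max_{\overline\cR}w>0 .
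\end{equation}

\emph{Step 3: sliding.}
The region $\cR$ may meet $D$, so \eqref{eq:R} is not yet a contradiction. For $\tau>0$ let
\[
w_\tau(r,z):=p(r,z+\tau)-q^+(r,z).
\]
By \eqref{eq:pz}, $w_\tau<0$ on $\partial\cR$. For large $\tau$, $w_\tau$ is harmonic in $\cR$ and hence negative. So there is $\tau>0$ for which $\max_{\overline\cR}w_\tau=0$. The maximum points form a nonempty compact subset of $\cR$.

Let $(r,z)$ be one of them. If $(r,z+\tau)\in\overline D$, then Lemma \ref{lem:basic}(1) gives $q^+\geq0$, $q^+_r\leq0$ and $q^+_z\leq0$ at $(r,z)$. Since $\lambda>0$, this contradicts Lemma \ref{lem:ruled}(2). Thus $w_\tau$ is harmonic near each maximum point, and the set of these points is also open. This is impossible.
\end{proof}

\subsection{A lower bound for the thickness}\label{sec:thin}
We next rule out the collapse of a branch to a disc.

\begin{proposition}\label{prop:thin}
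There is $b_0>0$ such that every lens other than a spheroid has $b\geq b_0$.
\end{proposition}

\begin{proof}
Suppose that $D_j$ are such lenses with $b_j\to0$. We shall use the following observation twice. Let $\Omega_j\subset D_j$ be axisymmetric sets of positive volume. Along a subsequence, $\one_{\Omega_j}/|\Omega_j|$ converges weakly to a radial probability measure $m$ on the unit disc in $\{z=0\}$. Assume that the projections of these measures to that plane have uniformly bounded densities near a point $y$. Then, by uniform integrability of the kernel,
\begin{equation}\label{eq:flatlimit}
U_{\Omega_j}(y,z_j)/|\Omega_j|\longrightarrow(G*m)(y,0)\qquad\text{whenever }z_j\to0 .
\end{equation}

First take $\Omega_j=D_j$, and put $M_j=|D_j|$. Monotonicity gives $2\pi s\sqrt{H_j(s)}\leq M_j$. The convex functions $H_j/M_j^2$ therefore converge, along a subsequence, locally uniformly in $(0,1)$. Write the limit as $\sigma^2$ with $\sigma\geq0$, so that $m$ has density $2\sigma$ for $0<s<1$. Since $U_{D_j}$ is affine in $s$ on $\partial D_j$, \eqref{eq:flatlimit} shows that $G*m$ is affine in $s$ on this part of the plane. By Lemma \ref{lem:flat}, $\sigma(\frac12)>0$.

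Next let $\ell_j$ be the tangent line of $H_j$ at $s=\frac12$. Put $E_j=\{t<\ell_j(s)\}$ and $\Omega_j=D_j\setminus E_j$, which has positive volume. On a fixed open interval $I\ni\frac12$, after passing to a subsequence, $H_j/M_j^2$ and $\ell_j/M_j^2$ converge uniformly to limits bounded away from zero. The projected density on $I$ is
\[
\frac{2(\sqrt{H_j}-\sqrt{\ell_j})}{|\Omega_j|}=\frac{2M_j}{\sqrt{H_j}+\sqrt{\ell_j}}\,\delta_j,\qquad\delta_j:=\frac{H_j-\ell_j}{M_j|\Omega_j|}.
\]
The functions $\delta_j$ are convex, nonnegative, bounded in $L^1(I)$, and zero at $\frac12$. A subsequence converges locally uniformly in $I$. So the new limit $m$ has a continuous density on $I$ that vanishes at $s=\frac12$.

On $\partial E_j$, the potential $U_{\Omega_j}=U_{D_j}-U_{E_j}$ differs from $p_j$ by an affine function of $s$. Since $D_j\subset\{|z|\leq b_j\}$, we have $|\partial_zp_j|\leq b_j$. Hence, on $\partial E_j$ and for each $s\in I$,
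\[
0\leq p_j\leq b_j\bigl(\sqrt{H_j}-\sqrt{\ell_j}\bigr)=o(|\Omega_j|).
\]
By \eqref{eq:flatlimit}, $G*m$ is affine on $I$. This contradicts Lemma \ref{lem:flat}.
\end{proof}

\section{The mass-shedding limit}\label{sec:limit}

\subsection{Existence of the global branch}
The two propositions give compactness as long as the equatorial gravity stays positive.

\begin{lemma}\label{lem:compact}
A sequence in $\cZ$ along which $g$ is bounded away from zero has a subsequence that converges in $\cZ$.
\end{lemma}

\begin{proof}
We may assume that $\eps_j>0$. By Proposition \ref{prop:thin} and the Arzel\`a--Ascoli theorem, a subsequence of the $H_j$ converges uniformly, and the limit defines a regular lens with $0<b\leq1$. In particular, $x\cdot\nabla p_j\leq-c<0$ on $\partial D_j$ for large $j$.

Differentiating $p_j\circ\Phi_j=0$ expresses $\nabla\phi_j$ as a smooth function of $\theta$, $b_j$, $\phi_j$ and $(\nabla p_j)\circ\Phi_j$. The $\nabla p_j$ are bounded in $C^\beta$ for every $\beta<1$, so the $\phi_j$ converge in $C^{1,\alpha}$ to some $\phi$. If they converge in $C^{m,\alpha}$, then so does $(\nabla U_{D_j})\circ\Phi_j=-\cS_{\Phi_j}[n_j]$, by (LR). Hence they converge in $C^{m+1,\alpha}$. It follows that $\phi_j\to\phi$ in $X$, and $\phi$ is convex.

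If $\phi\neq0$, then $\eps_j\to-\phi(\frac12)>0$. The limit lies in $\cZ$ by Lemma \ref{lem:basic}(3), Proposition \ref{prop:convex} and \eqref{eq:Hphi}.

If $\phi=0$, put $u_j=\phi_j/\|\phi_j\|_X$. Then $L_bu_j\to0$. By Lemma \ref{lem:linear}(1), a subsequence converges to a nonzero convex element of $\ker L_b$. Therefore $b=b_*$ and $v_j=u_j/|u_j(\frac12)|\to v_*$, so the limit is $Z_*$.
\end{proof}

\begin{lemma}\label{lem:noncompact}
The connected component $\cZ_0$ of $Z_*$ in $\cZ$ is not compact.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:linear}(1), $\cG$ is Fredholm of index $1$ near $\cZ$. So it is locally proper there, and $\cZ$ is locally compact. Suppose that $\cZ_0$ is compact. A compact component of a locally compact Hausdorff space lies in a compact open subset; call this subset $\cZ_1\subset\cZ$. Cover $\cZ_1$ by finitely many small open balls, with union $\cO$, so that $\cG$ is Fredholm and proper on $\overline\cO$ and
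\[
\cG^{-1}(0)\cap\overline\cO\cap\{\eps\geq0\}=\cZ_1 .
\]
By the Sard--Smale theorem \cite{Sma}, $\cG|_\cO$ has regular values $y$ arbitrarily close to $0$. For small $y$, properness shows that the compact set $\cG^{-1}(y)\cap\overline\cO\cap\{\eps\geq0\}$ lies in $\cO$, and that its points with $\eps=0$ are close to $Z_*$. By Lemma \ref{lem:linear}(3) there is exactly one such point, and $\eps$ is a local parameter there. The set is thus a compact one-dimensional manifold with exactly one boundary point, which is impossible.
\end{proof}

\subsection{Properties of the limiting figure}\label{sec:corner}
It remains to describe a lens whose equatorial gravity vanishes.

\begin{proposition}\label{prop:corner}
If a lens has $g=0$, then $h'(r)\to-1$ as $r\to1$.
\end{proposition}

\begin{proof}
The lens is not a ball, so $0<\lambda<1$. Use the meridian coordinates $(\xi,z)$ with $\xi=1-r$. Near the origin, $p$ is even in $z$, it satisfies $p(0)=0$ and $\nabla p(0)=0$, and its planar Laplacian $\lambda-\one_D-p_r/r$ is bounded. We claim that there are numbers $a(\rho)$ with
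\begin{equation}\label{eq:blowup}
p_\rho:=\rho^{-2}p(\rho\,\cdot)=a(\rho)(\xi^2-z^2)+O(1)\quad\text{in }C^{1,1/2}(B_2),\qquad\rho\to0 .
\end{equation}
To see this, write $p$ as a logarithmic potential plus a harmonic function. The part generated in $B_{4\rho}$ is bounded after rescaling, up to a constant. The rest is harmonic in $B_{4\rho}$, with third derivatives $O(1/\rho)$ in $B_{3\rho}$. So $p_\rho$ is a harmonic polynomial of degree at most two, plus $O(1)$. Evenness and the conditions at the origin bound all coefficients except that of $\xi^2-z^2$.

Put $\kappa(\xi)=h(1-\xi)/\xi$. We apply Fatou's lemma to \eqref{eq:pz} at $r=1$ and integrate in the angle. With $e=(1,0)$, this gives
\[
\liminf_{z\to0^+}\frac{-p_z}{z}\Big|_{r=1}\geq\frac1{2\pi}\int_{|y|<1}\frac{h\,dy}{(|y-e|^2+h^2)^{3/2}}\geq c\int_0^{1/2}\frac{\kappa}{1+\kappa^2}\,\frac{d\xi}{\xi}=:c\,\mathcal J .
\]

We show that $\mathcal J=\infty$. Since $\xi\kappa$ is increasing, $\kappa$ can descend from $\kappa_2$ to $\kappa_1$ only over an interval of logarithmic length at least $\log(\kappa_2/\kappa_1)$. So if $\mathcal J<\infty$, then $\kappa$ has a limit as $\xi\to0$, and the limit is $0$ or $\infty$. In both cases, evaluating \eqref{eq:blowup} at the point of $\partial D$ at distance $\rho$ shows that $a(\rho)$ is bounded. A sequence $p_\rho$ then converges in $C^1(B_2)$ to some $p_0$, with $p_0(0)=0$ and $\nabla p_0(0)=0$.

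If $\kappa\to0$, then $\Delta p_0=\lambda$ in $B_2$, and $p_0=\partial_zp_0=0$ on the positive $\xi$-axis. There $\partial_z^2p_0=\lambda>0$, which contradicts \eqref{eq:pz}. If $\kappa\to\infty$, then $p_0\geq0$ and $\Delta p_0=\lambda-1<0$ in $B_2\cap\{\xi>0\}$, which contradicts Hopf's lemma at the origin.

Hence $\mathcal J=\infty$. By \eqref{eq:blowup}, $-p_z/z=2a(\rho)+O(1)$ at $(\xi,z)=(0,\rho)$. Therefore $a(\rho)\to\infty$, and $p_\rho/a(\rho)\to\xi^2-z^2$ in $C^1(B_2)$. On the upper face it follows that $\kappa\to1$ and $-h'=-p_\xi/p_z\to1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:edge} and \ref{thm:branch}]
Let $\mathcal C$ be the family of lenses given by $\cZ_0$. Statements (1) and (2) of Theorem \ref{thm:branch} follow from the definition of $\cZ$, \eqref{eq:Hphi} and Lemma \ref{lem:basic}. The set $\cZ_0$ is closed in $\cZ$, so Lemmas \ref{lem:compact} and \ref{lem:noncompact} yield a sequence in $\mathcal C$ with $g\to0$. Statement (3) follows by connectedness.

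By Proposition \ref{prop:thin}, a subsequence converges uniformly to some $H\in\cV$ with $g=0$. Lemma \ref{lem:basic} and Proposition \ref{prop:corner} show that $D_H$ has all the properties listed in Theorem \ref{thm:edge}. This also proves (4).
\end{proof}

\appendix
\section{Auxiliary functions}

\subsection{Spheroidal functions}\label{app:spheroidal}
The oblate spheroidal coordinates with focal radius $1$ are given by
\[
s=(1+\zeta^2)(1-\nu),\qquad t=\zeta^2\nu,\qquad\nu=\theta_3^2 .
\]
They identify the meridian quadrant with $[0,\infty)\times[0,1]$, and $\{\zeta=0\}$ is the focal disc. The volume element is $(\zeta^2+\nu)\,d\zeta\,d\theta$. On axisymmetric functions,
\begin{equation}\label{eq:laplace}
(\zeta^2+\nu)\Delta=\cA+\cB,\qquad\cA=\partial_\zeta(1+\zeta^2)\partial_\zeta,\quad\cB=4\nu(1-\nu)\partial_\nu^2+(2-6\nu)\partial_\nu .
\end{equation}
Here $\cB$ is the Legendre operator in $\theta_3$. Let $P_n$ be the Legendre polynomials, and put
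\[
a_n(\zeta):=i^{-n}P_n(i\zeta),\qquad T_n(\zeta):=\int_\zeta^\infty\frac{d\tau}{(1+\tau^2)a_n(\tau)^2},\qquad\Lambda_n:=a_n^2T_n .
\]
The functions $a_n$ and $a_nT_n$ solve $\cA y=n(n+1)y$. They give the regular interior harmonic and the decaying exterior harmonic, respectively. Matching them shows that the layer $P_n(\theta_3)\,d\theta$ on a coordinate spheroid has surface potential $\Lambda_n(\zeta)P_n(\theta_3)$. For focal radius $c$, this is divided by $c$. The next lemma is classical and goes back to \cite{Poi}.

\begin{lemma}\label{lem:Lambda}
For $\zeta>0$, the numbers $\Lambda_n(\zeta)$ decrease strictly along even $n$. The function $\Lambda_1-\Lambda_4$ has exactly one positive zero $\zeta_*$, and it is simple. We set $b_*:=\zeta_*/\sqrt{1+\zeta_*^2}$.
\end{lemma}

\begin{proof}
For even $n$, $1/\Lambda_n(\zeta)$ is the minimum of $\int_0^\infty[(1+\tau^2)y'^2+n(n+1)y^2]\,d\tau$ over decaying $y$ with $y(\zeta)=1$. This gives the monotonicity.

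The function $f=(\Lambda_1-\Lambda_4)/a_4^2$ satisfies $f'=T_1\,(a_1^2/a_4^2)'$. The ratio $a_4/a_1=(35\zeta^3+30\zeta+3/\zeta)/8$ is strictly convex and has a minimum. So $f'$ is positive up to one point and negative after it. Since $f(0+)<0$ and $f(\infty)=0$, the claim follows.
\end{proof}

The following functions are the comparison functions in Proposition \ref{prop:convex}.

\begin{lemma}\label{lem:ruled}
Let $\zeta_0>0$ and $\mu\in\R$, and let $l$ be an affine function of $\nu$. There is a function $q=f(\zeta)+d(\zeta)\nu$, with $f,d$ analytic on $\R$, such that $\Delta q=\mu$ for $\zeta>0$, and $q=0$, $q_\zeta=l$ at $\zeta=\zeta_0$. Moreover:
\begin{enumerate}
\item As $\zeta\to\infty$, $q-\frac\mu4r^2$ is a linear combination of $1$ and $(3\zeta^2+1)(3\nu-1)$, up to an affine function of $\nu$ that tends to zero.
\item Let $\mu>0$. At any point with $\zeta>\zeta_0$ and $r,z>0$ where $q_r\leq0$ and $q_z\leq0$, we have $q<0$.
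\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:laplace}, the equation is the linear system
\[
\cA d-6d=\mu,\qquad\cA f+2d=\mu\zeta^2,
\]
which we solve with the given data at $\zeta_0$. The function $q-\frac\mu4r^2$ is harmonic and affine in $\nu$. So it is a combination of $a_nP_n$ and $a_nT_nP_n$ with $n=0,2$, which gives (1).

For (2), let the point be $(\zeta_1,\nu)$ and put $d_1=d(\zeta_1)$. On $[\zeta_0,\zeta_1]$ write $d=d_1y+e$, where
\[
\cA y=6y,\quad y(\zeta_0)=0,\quad y(\zeta_1)=1;\qquad\cA e=6e+\mu,\quad e(\zeta_0)=e(\zeta_1)=0 .
\]
Since $\cA\zeta=2\zeta\leq6\zeta$, the maximum principle gives $0\leq y\leq\zeta/\zeta_1$. It also gives $-\mu/6\leq e\leq0$, so that $\mu\nu+(6\nu-2)e\geq0$. With $m:=\max\{(1-3\nu)d_1,0\}$, we obtain
\[
\cA q=\mu(\zeta^2+\nu)+(6\nu-2)d>-2m\,\zeta/\zeta_1 .
\]
Multiply by $\eta(\zeta)=\arctan\zeta-\arctan\zeta_0$ and integrate by parts, with $\nu$ fixed. At the given point this yields
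\begin{equation}\label{eq:qbound}
q=\eta(\zeta_1)(1+\zeta_1^2)q_\zeta-\int_{\zeta_0}^{\zeta_1}\eta\,\cA q\,d\zeta<\eta(\zeta_1)\bigl[(1+\zeta_1^2)q_\zeta+m\zeta_1\bigr].
\end{equation}
By assumption $q_s,q_t\leq0$ there. The chain rule gives
\[
q_\zeta=-2\zeta_1\bigl[(1-\nu)|q_s|+\nu|q_t|\bigr],\qquad d_1=(1+\zeta_1^2)|q_s|-\zeta_1^2|q_t| .
\]
Since $1-3\nu\leq2(1-\nu)$ and $3\nu-1\leq2\nu$, it follows that $m\zeta_1\leq-(1+\zeta_1^2)q_\zeta$. Now \eqref{eq:qbound} gives $q<0$.
\end{proof}

\subsection{Two facts about harmonic functions}
The first fact describes the signs near a contact point.

\begin{lemma}\label{lem:rays}
Let $\Gamma$ be a smooth surface of revolution, symmetric in $z$. Let $x_0$ be a point of $\Gamma$ in the meridian quadrant, and let $\rho$ be the meridian distance to it. Put $k=6$ if $x_0$ is a pole or lies on the equator, and $k=4$ otherwise. Let $w\not\equiv0$ be harmonic near $x_0$, axisymmetric, and even in $z$. Let $V$ be a smooth vector field that is nonzero and normal to $\Gamma$ at $x_0$. Suppose that, on $\Gamma$,
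\[
w=O(\rho^k),\qquad\partial_Vw=-\kappa\rho^{k-2}+O(\rho^{k-1}),\qquad\kappa\geq0 .
\]
Then there are three short open segments issuing from $x_0$ into the open quadrant, transversal to $\Gamma$ and on the side of $V$, on which $w$ is, in angular order, negative, positive and negative.
\end{lemma}

\begin{proof}
Let $W$ be the first nonzero homogeneous Taylor term of $w$, and let $n$ be its degree. It is harmonic. If $n<k-1$, its Cauchy data on the tangent plane vanish, which is impossible.

At a point interior to the quadrant, $W=c\rho^n\sin(n\vartheta+\vartheta_0)$, and the admissible directions fill an angle $\pi$. At the equator $W=c\rho^n\cos n\vartheta$, and at a pole $W=c\rho^nP_n(\cos\vartheta)$. In these two cases $\vartheta\in(0,\pi/2)$ is measured from $V$.

If $n\geq k$, then $W$ changes sign at least three times over the admissible directions, which suffices. If $n=k-1$, then $W$ vanishes on the tangent plane, and so $\kappa>0$. In this case $W$ is negative next to the tangent plane and changes sign exactly twice.
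\end{proof}

The second fact concerns flat distributions of mass.

\begin{lemma}\label{lem:flat}
Let $m$ be a radial probability measure with compact support in $\{z=0\}$. Suppose that near the circle $s=s_0>0$ it has a continuous density, and that $G*m$ is affine in $s$ on the plane there. Then the density is positive at $s_0$.
\end{lemma}

\begin{proof}
Near the circle, the harmonic function $G*m$ in $\{z>0\}$ is continuous up to the plane and has smooth boundary values. So the density $-2\partial_z(G*m)$ is smooth. Suppose that it vanishes at $s_0$. Being nonnegative, it is then $O((s-s_0)^2)$.

The potential, within the plane, of a unit mass on the circle $s=s'$ is
\[
K(s,s')=\frac1{4\pi}\sum_{i\geq0}\frac1{16^{i}}\binom{2i}{i}^2\frac{\min(s,s')^{i}}{\max(s,s')^{i+1/2}} .
\]
Hence $K_{ss}>0$ for $s\ne s'$. Split $m$ with a smooth cutoff at distance $\delta$ from $s_0$. As $\delta\to0$, the density of the near part tends to zero in $C^{1,1/2}$, so its potential on the plane tends to zero in $C^2$. By Fatou's lemma for the far part,
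\[
0=\partial_s^2(G*m)\big|_{s=s_0,\,z=0}\geq\int K_{ss}(s_0,s')\,dm>0,
\]
which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHPS} A. Acker, A. Henrot, M. Poghosyan and H. Shahgholian, \emph{The multi-layer free boundary problem for the $p$-Laplacian in convex domains}, Interfaces Free Bound. 6 (2004).

\bibitem{AFT} C. J. Amick, L. E. Fraenkel and J. F. Toland, \emph{On the Stokes conjecture for the wave of extreme form}, Acta Math. 148 (1982).

\bibitem{ASW} J. Andersson, H. Shahgholian and G. S. Weiss, \emph{Uniform regularity close to cross singularities in an unstable free boundary problem}, Comm. Math. Phys. 296 (2010).

\bibitem{AKM} M. Ansorg, A. Kleinw\"achter and R. Meinel, \emph{Uniformly rotating axisymmetric fluid configurations bifurcating from highly flattened Maclaurin spheroids}, Mon. Not. R. Astron. Soc. 339 (2003), 515.

\bibitem{Bar} J. M. Bardeen, \emph{A reexamination of the post-Newtonian Maclaurin spheroids}, Astrophys. J. 167 (1971), 425.

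\bibitem{BN} H. Berestycki and L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991).

\bibitem{CF} L. A. Caffarelli and A. Friedman, \emph{Convexity of solutions of semilinear elliptic equations}, Duke Math. J. 52 (1985).

\bibitem{Cha} S. Chandrasekhar, \emph{Ellipsoidal Figures of Equilibrium}, Yale University Press, 1969.

\bibitem{ES} Y. Eriguchi and D. Sugimoto, \emph{Another equilibrium sequence of self-gravitating and rotating incompressible fluid}, Prog. Theor. Phys. 65 (1981), 1870.

\bibitem{Fra} L. E. Fraenkel, \emph{An Introduction to Maximum Principles and Symmetry in Elliptic Problems}, Cambridge University Press, 2000.

\bibitem{HMW} Z. Hassainia, N. Masmoudi and M. H. Wheeler, \emph{Global bifurcation of rotating vortex patches}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{HQSW} T. Y. Hou, X. Qin, Y. Sire and Y. Wu, \emph{Self-similar blow-up profile for the one-dimensional reduction of generalized SQG with infinite energy}, arXiv:2603.11301.

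\bibitem{HQWW} D. Huang, X. Qin, X. Wang and D. Wei, \emph{Self-similar finite-time blowups with smooth profiles of the generalized Constantin--Lax--Majda model}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{HTZ} D. Huang, J. Tong and X. Zheng, \emph{Uniformly rotating vortex patches with 90-degree corners}, arXiv:2608.13134.

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978).

\bibitem{LR} M. Lanza de Cristoforis and L. Rossi, \emph{Real analytic dependence of simple and double layer potentials upon perturbation of the support and of the density}, J. Integral Equations Appl. 16 (2004).

\bibitem{Lic} L. Lichtenstein, \emph{Gleichgewichtsfiguren rotierender Fl\"ussigkeiten}, Springer, 1933.

\bibitem{MW} R. Monneau and G. S. Weiss, \emph{An unstable elliptic free boundary problem arising in solid combustion}, Duke Math. J. 136 (2007).

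\bibitem{Poi} H. Poincar\'e, \emph{Sur l'\'equilibre d'une masse fluide anim\'ee d'un mouvement de rotation}, Acta Math. 7 (1885).

\bibitem{Sma} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).

\bibitem{SW} W. A. Strauss and Y. Wu, \emph{Rapidly rotating stars}, Comm. Math. Phys. 368 (2019).

\bibitem{WZZ} Y. Wang, G. Zhang and M. Zhou, \emph{Boundary regularity of uniformly rotating vortex patches and an unstable elliptic free boundary problem}, arXiv:2306.03498.

\end{thebibliography}

\end{document}
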